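\documentclass{amsart}
\usepackage{amssymb}
\usepackage[margin=1.2in]{geometry}
\usepackage[shortlabels]{enumitem}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Bin}{Bin}
\DeclareMathOperator{\Po}{Po}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}

\begin{document}
\title{Exact critical exponents for the frog model on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the frog model, random walks wake the sleeping particles at the sites they visit. We consider it on $d$-ary trees at the density that separates transience from recurrence. For each sufficiently large fixed $d$, the tree of height $n$ is covered in time $n^{1+1/a+1/b+o(1)}$, and the first return to the root of the infinite tree has tail $t^{-a+o(1)}$. The exponents $a=a_d$ and $b=b_d$ satisfy $\Gamma(1-a)^2/\Gamma(1-2a)=\Gamma(1+b)^2/\Gamma(1+2b)$.
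\end{abstract}
\maketitle

\section{Introduction}

Put one active particle at the root of a graph and an independent $\Poi(\mu)$ number of sleeping particles at every other vertex. The particles are called frogs. Active frogs take simple random walks in discrete time, and a sleeping frog becomes active when its vertex is first visited. This is the \emph{frog model}. Benjamini asked for its \emph{cover time} $\Cc$, the time needed to visit all vertices, on the $d$-ary tree $\TT_d^n$ of height $n$.

On the infinite tree $\TT_d$ there is a critical density $\mu_c=\mu_c(d)$. The root is almost surely visited finitely often if $\mu<\mu_c$ and infinitely often if $\mu>\mu_c$ \cite{HJJ2}, and $\mu_c$ is of order $d$ \cite{JJ}. On the finite tree, Hermon \cite{Her} showed that $\Cc$ lies between $cn\log n$ and $e^{C\sqrt n}$ at every density. Hoffman, Johnson, and Junge \cite{HJJ} proved that the lower bound is attained for $\mu\geq Cd^2$ and the upper bound for $\mu\leq d/100$. They asked whether there is any other phase and what happens at a critical density \cite[Question~1.2]{HJJ}, and they singled out criticality on finite and infinite trees because of its connection with self-organized criticality. We determine the critical exponents on both trees when the degree is large.

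The exponents obey a relation known from the mode-coupling theory of glasses \cite{Got}. Physicists have found the same relation for kinetically constrained spin models on trees; see \cite{SBT,PR}. Polynomial bounds at criticality have been proved for such a model \cite{CMRT} and for Ising Glauber dynamics on trees \cite{DLP}. The same ratio of Gamma functions determines the longest increasing subsequence of the Brownian separable permuton \cite{ABBDS}, which is also built from connections in series and in parallel.

\subsection*{Result}
Let $R$ be the first positive time at which a frog occupies the root of $\TT_d$. Each $\lambda\in(0,1)$ determines a unique $a\in(0,1/2)$ and $b>0$ by
\begin{equation}\label{eq:gotze}
\frac{\Gamma(1-a)^2}{\Gamma(1-2a)}=\lambda=\frac{\Gamma(1+b)^2}{\Gamma(1+2b)}.
\end{equation}

\begin{thm}\label{thm:main}
There is $d_0$ such that for each $d\geq d_0$ there is $\lambda_d\in(0,1)$ with the following properties. Let $\mu=\mu_c(d)$, let $a,b$ solve \eqref{eq:gotze} with $\lambda=\lambda_d$, and put $\gamma=1+1/a+1/b$.
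\begin{enumerate}[(a)]
\item For every $\delta>0$, the cover time of $\TT_d^n$ satisfies
\[\lim_{n\to\infty}\P\bigl[n^{\gamma-\delta}\leq\Cc\leq n^{\gamma+\delta}\bigr]=1.\]
\item On $\TT_d$, we have $\P[t<R<\infty]=t^{-a+o(1)}$ as $t\to\infty$.
\end{enumerate}
As $d\to\infty$, we have $\lambda_d\to1/2$. The limiting exponents are $a\approx0.395$, $b=1$, and $\gamma\approx4.53$.
\end{thm}

The critical model is therefore in a third phase, distinct from both phases of \cite{HJJ}. Parts (a) and (b) hold at fixed degree, with no error depending on $d$. In particular, the return exponent of the infinite tree determines the cover time exponent of the finite tree exactly. The number $\lambda_d$ is defined in Proposition~\ref{prop:expand} through the second derivative of a recursion at its fixed point. We have no closed formula for it, and our proof does not reach small degrees.

\begin{question}
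Does Theorem~\ref{thm:main} hold for all $d\geq2$? Does $\lambda_d$ really vary with $d$?
\end{question}

\subsection*{Description of proof}
We treat a subtree as a random machine that receives frogs from its parent and sends frogs back. Its law satisfies a recursion in the height $k$. If time is ignored, this recursion has a fixed point $\nu_*$ at $\mu_c$. In Section~\ref{sec:fixed} we show that $\nu_*$ has one neutral direction, and that this direction has one copy for each possible delay when time is restored. The large degree gives us a spectral gap and a nonzero quadratic term. The coefficients that we use are those of the fixed tree.

Let $\theta_k(t)$ measure, along the neutral direction, what a subtree of height $k$ returns within time $t$. Two slow connections can be used side by side, or one after the other, in which case their delays add. In Section~\ref{sec:equation} we turn this into the approximate equation
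\[
\theta_{k+1}(t)-\theta_k(t)\approx S\Bigl(\frac{d}{dt}(\theta_k*\theta_k)(t)-\lambda_d\,\theta_k(t)^2\Bigr).
\]
The difficulty is that short delays are far more common than long ones, so their effect must be shown to be smaller than a term of second order.

The right side vanishes for $-t^{-a}$ and for $t^b$. In Section~\ref{sec:relax} we compare $\theta_k$ with sums of nearby powers. Roughly, $\theta_k(t)$ follows $-t^{-a}$ until it has size $1/k$, at time $k^{1/a}$. The frogs reflected at the leaves then make it positive, and it grows like $t^b$, reaching order one at time $k^{1/a+1/b}$. This is the time the frogs need to advance by one level. In Section~\ref{sec:cover} we show that the cover time is $n^{1+o(1)}$ times as long.

Two ideas come from \cite{HJJ}: controlling a doubling of time by an all-awake bound (Lemma~\ref{lem:double}), and the cascade toward a leaf (Section~\ref{sec:cover}). Our machines are timed versions of the abelian processors of Dhar \cite{Dha} and Bond and Levine \cite{BL}.

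\section{Preliminaries}

\subsection*{Notation}
Throughout, $d$ is large and $d/10\leq\mu\leq d$. Constants $c,C$ are absolute unless we say otherwise, while $c_d,C_d$ may depend on $d$. We write $o_d(1)$ for a quantity that vanishes as $d\to\infty$, and $\preceq$ for stochastic domination. We omit integer parts when they do not matter.

Let $\TT(v)$ be the subtree of $v$ and its descendants. A \emph{branch} is such a subtree with its sleeping frogs. An \emph{input} is a frog that jumps to $v$ from its parent, and an \emph{output} is a frog that makes the opposite jump. We use two random walk estimates.
\begin{enumerate}[(W1)]
\item A walk started $r$ levels below $v$ hits $v$ before the leaves with probability at most $d^{-r}$. It hits $v$ within $6r$ steps with probability at least $d^{-r}/2$.
\item If $Ck\log d\leq s\leq d^k$, a walk on $\TT_d^k$ hits the root within $s$ steps with probability at least $csd^{-k}$ \cite[Lemma~4.5]{HJJ}.
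\end{enumerate}
For (W1), the hitting probability on $\TT_d$ is $d^{-r}$, the conditioned walk takes at most $3r$ steps on average, and reflection at the leaves only shortens the hitting time.

\subsection{Branches as processors}
We measure time in \emph{rounds}: a jump toward the root takes one round and a jump away from it takes none. A chain of frog paths from the root to level $i$ with $u$ upward jumps has length $i+2u$. So a vertex at level $i$ that is first visited in round $u$ is first visited at time $i+2u$.

Fix a \emph{horizon} $t\geq0$. A \emph{schedule} is a nondecreasing function $x\colon\{0,\dots,t\}\to\{0,1,\dots\}$, counting arrivals up to each round. Its delay is $Dx(u)=x(u-1)$, where $x$ vanishes at negative times. A \emph{processor} is a monotone map $P$ from schedules to schedules that commutes with $D$, has $P0=0$, and is such that $Px(u)$ depends only on $x(0),\dots,x(u)$. Write $N^u(k)$ for $Px(u)$ when $x\equiv k$, and put
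\[H=\sup_{k\geq0}\bigl(N^t(k)-k/100\bigr).\]
A processor is \emph{static} if $Px(u)=N(x(u))$ for a function $N$, with which we identify it. We always have $D^uN^u\leq P\leq N^t$, and we call $N^t$ the \emph{envelope} of $P$. If $P$ has law $\nu$, then $\nu^u$ is the law of $N^u$. The \emph{mean} of a static law is $\E N(1)$. The law of the processor with no outputs is $\delta_0$.

We \emph{glue} processors $P_1,\dots,P_d$ at a new vertex as follows. The vertex has $\eta\sim\Poi(\mu)$ frogs, released by the first input. Attach an independent uniform direction in $\{0,\dots,d\}$ to each of these frogs, to the $j$th input, and to the $j$th output of $P_i$, for all $i$ and $j$. Each frog at the vertex leaves at once, as an output if its direction is $0$ and as an input to $P_i$ if its direction is $i$. This defines a processor $G(P_1,\dots,P_d)$, monotone in its arguments. Let $\Psi\nu$ be its law when the $P_i$ are i.i.d.\ with law $\nu$, and let $\Phi=D\Psi$.

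For a fixed schedule, the directions are i.i.d.\ in the order in which they are used. Hence a branch of height $k$ acts as a processor of law
\[\nu_k=\Phi^k\nu_0,\]
where $\nu_0$ is the law of $x\mapsto D(x+\eta\1_{x>0})$. For $k>t$ this law does not depend on $k$ or on $\nu_0$, and it is the law $\nu_\infty$ of the infinite branch.

\begin{lemma}\label{lem:blur}
Let $G$ be obtained by gluing along a finite tree. Suppose that processors $P_i$ in this system make at most $n_i$ outputs, and that each is replaced by a processor between $D^{y_i}P_i$ and $P_i$. Then the result lies between $D^YG$ and $G$, where $Y=\sum_in_iy_i$.
\end{lemma}
\begin{proof}
List the outputs of the $P_i$ in the order in which they originally occur. By induction, monotonicity, and commutation with $D$, the $m$th of them is postponed by at most the sum of the $y$'s belonging to the first $m$.
\end{proof}

Let $P^{(k)}x=P(x\wedge k)$. For a signed measure $\sigma$ on processors, define
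\[
\|\sigma\|=\sum_{k\geq0}\ \sum_{P=P^{(k)}}2^{N^t(k)-k}\,\bigl|\sigma\{P'\colon P'^{(k)}=P\}\bigr|.
\]
Note that $\|\delta_P\|\leq C2^H$, and that $\nu\mapsto\nu^u$ does not increase the norm.

\begin{lemma}\label{lem:multi}
Given $\eta$, gluing is a $d$-linear map of norm at most $2^{\eta+1}$.
\end{lemma}
\begin{proof}
Fix $P_i=P_i^{(k_i)}$, and let $n_i=N_i^t(k_i)$. Consider the event that the glued envelopes, given $k$ inputs, deliver exactly $k_i$ inputs to child $i$ for every $i$. On this event the $P_i$ determine $G^{(k)}$, and conservation of frogs gives $N^t(k)-k\leq\eta+\sum(n_i-k_i)$. The values of $k$ for which the event occurs form an interval. It extends by one only if the next input has direction $0$, so its mean length is at most $2$.
\end{proof}

\subsection{Gluing at large degree}
At horizon $1$, let $\Po(m_0,m_1)$ be the law of the processor that ignores all inputs but the first, to which it responds with $\Poi(m_0)$ outputs at once and an independent $\Poi(m_1-m_0)$ outputs one round later. Write $\Po(m)=\Po(m,m)$ and $g(m)=1-e^{-m}$. Laws depending on $d$ are \emph{flat} if $\P[P^{(k)}\neq P^{(1)}]=o_d(1)$ for each $k$.

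\begin{lemma}\label{lem:lln}
Fix $M$, and glue independent processors with $\E e^{H/M}\leq M$.
\begin{enumerate}[(a)]
\item For large $d$ and $2\leq z\leq d^{1/4}$, the number $X$ of frogs sent in a given direction when there are $k$ inputs satisfies $\E z^X\leq\exp\bigl(2zk/d+3z(1+\max_i\E H_i)\bigr)$.
\item If the processors have a common law $\nu$ and the horizon is at most $1$, then $\Psi\nu$ is flat, and under it $\E H\leq\E N^t(1)+o_d(1)$.
\item If also $\nu$ is flat, $\E N^u(1)\to m_u$, and $\mu/d\to\bar\mu$, then $\|\Psi\nu-\Po(m_0',m_1')\|\to0$, where
\begin{equation}\label{eq:limit}
m_0'=\bar\mu+g(m_0')m_0,\qquad m_1'=\bar\mu+g(m_1')m_0+g(m_0')(m_1-m_0).
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The number of departures from the vertex is at most $(k+\eta+\sum H_i)/0.99$, which is independent of the sequence of directions used. So $\E z^X\leq\E\exp(2z(k+\eta+\sum H_i)/d)$. Expand each factor to first order.

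(b) Giving $k$ inputs in round $0$ has the same law as giving one and replacing $\eta$ by $\eta+k-1$, a change of $O(kd^{-1/2})$ in total variation. Since $N^u(k)\geq N^u(1)$ and both are tight, they are equal with probability $1-o_d(1)$. Now $P^{(1)}x\leq P^{(k)}x\leq P(k\1_{x>0})$ gives flatness. Part (a) controls large $k$ and gives uniform integrability.

(c) After $yd$ departures in round $0$, a fraction $g(y)+o_d(1)$ of the children have had an input. The number of frogs that have been at the vertex is then $d(\bar\mu+g(y)m_0+o_d(1))$. This holds in probability, locally uniformly in $y$. The round ends when this number equals $yd$, and the concave function $\bar\mu+g(y)m_0-y$ changes sign only at $m_0'$. In round $1$ the children reached in round $0$ release $dg(m_0')(m_1-m_0)$ more frogs, and the same argument applies. The counts in direction $0$ are asymptotically Poisson. Parts (a) and (b) give convergence in norm.
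\end{proof}

Let $A$ be the large absolute constant of Lemma~\ref{lem:grow}, whose proof does not use Sections~\ref{sec:fixed}--\ref{sec:relax}. Call a law \emph{tame} if
\[\E H\leq A+1\qquad\text{and}\qquad\E z^H\leq e^{4(A+3)z}\quad\text{for }2\leq z\leq d^{1/4}.\]
Apply Lemma~\ref{lem:lln} to the envelopes and sum (a) over $k$. This gives a closure property.
\begin{enumerate}
\item[(T)] If $\E e^{H/M}\leq M$ and $\E H\leq A+1$ under $\nu$, and $\Psi\nu^t$ has mean at most $A$, then $\Psi\nu$ and $\Phi\nu$ are tame.
\end{enumerate}
We use it only for an absolute constant $M$.

\section{The critical fixed point}\label{sec:fixed}

The static laws $\Psi^j\delta_0$ increase to the law of the total output of the infinite branch.

\begin{prop}\label{prop:crit}
We have $\mu_c/d\to1/e$. At $\mu=\mu_c$ the limit $\nu_*$ of $\Psi^j\delta_0$ is tame, $\Psi\nu_*=\nu_*$, and $\|\nu_*-\Po(1)\|=o_d(1)$. For $\mu>\mu_c$, some $\Psi^j\delta_0$ has mean larger than $A$.
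\end{prop}
\begin{proof}
Let $m_j$ be the mean of $\Psi^j\delta_0$. As long as $m_j\leq A$ these laws are tame and flat, and $m_{j+1}$ is given by \eqref{eq:limit} up to a uniform $o_d(1)$. The map in \eqref{eq:limit} is increasing, and $m'-m=(\bar\mu-m'e^{-m'})/g(m')$. For $\bar\mu<1/e$ it sends $[0,1]$ into $[0,1)$, and for $\bar\mu>1/e$ its iterates diverge. So $\mu_*=\sup\{\mu\colon\sup_jm_j\leq A\}$ satisfies $\mu_*/d\to1/e$.

Each $m_j$ is lower semicontinuous in $\mu$, so at $\mu_*$ the limit is a tame fixed point. Its mean tends to $1$, the only fixed point of \eqref{eq:limit} at $\bar\mu=1/e$. Since $H<\infty$, the model at $\mu_*$ is transient. For $\mu>\mu_*$, the first iterate with mean above $A$ is nearly Poisson, so $\P[N(1)\geq A/4]>1/2$. Repeated use of Lemma~\ref{lem:grow}(a) then shows that one input yields infinitely many outputs with positive probability. Hence $\mu_*=\mu_c$.
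\end{proof}

From now on $\mu=\mu_c$, unless we say otherwise. Let $\mathcal X$ be the closed span of differences of laws of finite norm. For $0\leq u\leq t$, let $r_u^\infty\in\mathcal X$ be the change in $\Po(1)$ caused by adding one output $u$ rounds after the first input. For a function $\theta$ on $\{0,\dots,t\}$, put $\theta(-1)=0$, $\Delta\theta(x)=\theta(x)-\theta(x-1)$, and
\begin{equation}\label{eq:Q}
Q[\theta](u)=B\,\theta(u)^2-S\sum_{x,y\leq u<x+y}\Delta\theta(x)\Delta\theta(y),
\end{equation}
where $B$ and $S$ are the constants below.

\begin{prop}\label{prop:expand}
The following hold uniformly in the horizon.
\begin{enumerate}[(a)]
\item For $\sigma\in\mathcal X$, we have $\Psi(\nu_*+\sigma)=\nu_*+\sum_{p\geq1}\Psi_p(\sigma,\dots,\sigma)$, where $\Psi_p$ is symmetric and $p$-linear with $\|\Psi_p\|\leq C^p$. Write $L=\Psi_1$.
\item There are vectors $r_u=r_u^\infty+o_d(1)$ and functionals $\ell_u$ of bounded norm such that $\Pi\sigma=\sum_u(\ell_u-\ell_{u-1})(\sigma)r_u$ is a projection of bounded norm onto the span of the $r_u$, where $\ell_{-1}=0$. We have $\|L^j-\Pi\|\leq\rho^j$ for $j\geq1$, with $\rho=o_d(1)$. The image of $r_s$ under $\nu\mapsto\nu^u$ is $r_0\1_{s\leq u}$.
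\item There are constants $B=\frac1{2(e-1)}+o_d(1)$ and $S=\frac1{e-1}+o_d(1)$, depending only on $d$, such that $\ell_u\Psi_2(\Pi\sigma,\Pi\sigma)=Q[\theta](u)$ when $\theta(x)=\ell_x(\sigma)$.
\end{enumerate}
\end{prop}

We define $\lambda_d=1-B/S$, so that $\lambda_d\to1/2$, and we put $\theta_\nu(u)=\ell_u(\nu-\nu_*)$. For a static law this is a number $\theta_\nu$. By (b),
\begin{equation}\label{eq:ell}
\ell_u(\sigma)=\lim_{j\to\infty}\int N^u(1)\,d(L^j\sigma)\Big/\int N(1)\,dr_0.
\end{equation}
Moreover, $L^j(\nu-\nu_*)$ is $d^j$ times the change in law at the top of a tree of depth $j$ when one of the bottom processors has law $\nu$ in place of $\nu_*$. So $\theta_\nu(u)$ is nondecreasing in $u$ and in $\nu$, and it does not depend on the horizon. By Lemma~\ref{lem:blur}, if $P$ has at most $K$ outputs, then
\begin{equation}\label{eq:lip}
D^yP\leq P'\leq P\quad\Longrightarrow\quad\theta_{\delta_P}(u-Ky)\leq\theta_{\delta_{P'}}(u)\leq\theta_{\delta_P}(u)\quad\text{for }u\geq Ky.
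\end{equation}

\begin{lemma}\label{lem:slow}
There is an absolute $c_0>0$ with the following property. Let the horizon be at most $1$, and put $\sigma_j=\Psi^j\nu-\nu_*$, $\theta_j=\theta_{\Psi^j\nu}$, and $|\theta_j|=\max_u|\theta_j(u)|$. If $\|\sigma_0\|\leq c_0$, then as long as $|\theta_j|\leq c_0$,
\begin{align*}
\|\sigma_j-\Pi\sigma_j\|&\leq C\bigl(4^{-j}\|\sigma_0\|+|\theta_j|^2\bigr),\\
\theta_{j+1}&=\theta_j+Q[\theta_j]+O\bigl(|\theta_j|^3+2^{-j}\|\sigma_0\|^{3/2}\bigr).
\end{align*}
\end{lemma}
\begin{proof}
Let $y_j=\|\sigma_j-\Pi\sigma_j\|$. Both $y_{j+1}-\rho y_j$ and $|\theta_{j+1}-\theta_j|$ are at most $C(y_j+|\theta_j|)^2$, which gives the first bound by induction. The error in the second is $O(y_j|\theta_j|+y_j^2+|\theta_j|^3)$.
\end{proof}

\subsection{Establishing Proposition~\ref{prop:expand}}

\begin{proof}[Proof of (a)]
The expansion comes from multilinearity. For $p>c_1d$, where $c_1$ is a small absolute constant, Lemma~\ref{lem:multi} gives $\|\Psi_p\|\leq C^d$, which suffices. Let $p\leq c_1d$.

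For $P=P^{(k)}$, put $\chi_{k,P}=\delta_P-\delta_{P^{(k-1)}}$. By telescoping, each $\sigma\in\mathcal X$ equals $\sum_{k\geq1,P}\sigma\{P'^{(k)}=P\}\chi_{k,P}$. Fix $(k_i,P_i)$ for $i\leq p$, with $n_i=N_i^t(k_i)$. It suffices to prove
\begin{equation}\label{eq:master}
\|\Psi_p(\chi_{k_1,P_1},\dots,\chi_{k_p,P_p})\|'\leq C^p\prod_i2^{n_i/4}4^{-k_i},
\end{equation}
where the stronger norm $\|\cdot\|'$ has weights $4^{N^t(k)}2^{-k/2}$. Call children $1,\dots,p$ \emph{special}. The others have law $\nu_*$. Allow at most $k$ inputs, and let $n=\sum n_i$.

First give one input and suppress the special children's outputs. Call the frogs that move \emph{base} frogs. Under any schedule, they move in the round of the first input. Next release the other $k-1$ inputs and all $n$ special outputs. Move these frogs and those they release one at a time, and call them all \emph{extra}. An extra frog is in family $0$ if it descends from an input, and in family $i$ if it descends from an output of $P_i$. It makes a \emph{collision} if its direction is in $\{0,\dots,p\}$ or was taken by an earlier extra frog. A collision links its family to the family numbered by that direction, or to that of the first extra frog to take it.

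Let $V$ be the number of collisions, and let $X$ be the number of base and extra frogs with directions in $\{0,\dots,p\}$. If $V<p$, some family $i$ is not linked to family $0$ through any chain, and then $G^{(k)}$ does not depend on $P_i$. So the $p$-fold difference of $\delta_{G^{(k)}}$ vanishes. It also vanishes unless each special child $i$ receives at least $k_i$ frogs, in which case $N^t(k)+\sum k_i\leq X$. Hence \eqref{eq:master} follows from
\begin{equation}\label{eq:collide}
\tbinom dp\,\E[4^X;V\geq p]\leq C^p2^{(n+k)/4}.
\end{equation}

Generate the base directions by independent rate one Poisson processes $\pi_0,\dots,\pi_d$, run until the time $U$ of the last base departure. The number of base frogs lies between $\eta$ and $2(1+\eta+\sum H_j)$. So $U\in[0.3,4]$ except with probability $e^{-cd}$. As in Lemma~\ref{lem:lln}(a), $\E16^X\leq\exp(Cp(1+(n+k)/d))$. By Cauchy--Schwarz, the exceptional event contributes an acceptable amount to \eqref{eq:collide} if $c_1$ is small.

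For $j>p$, let
\[Y_j=\sup\{N_j(i+r)-N_j(i)-r/100\colon \pi_j(0.3)\leq i\leq\pi_j(4),\ r\geq0\}.\]
These are i.i.d., with $0\leq Y_j\leq H_j+\pi_j(4)/100$. Proposition~\ref{prop:crit} and Lemma~\ref{lem:lln}(a) give $\E Y_j\leq e^{-0.3}+o_d(1)<0.75$. The directions $\xi_1,\xi_2,\dots$ of the extra frogs are independent of all this. If $U\in[0.3,4]$ and there are more than $z$ extra frogs, then
\[0.99z<n+k+\sum_{j>p,\ j\in\{\xi_1,\dots,\xi_z\}}Y_j.\]
Given the $\xi$'s, this has probability at most $e^{c(n+k)-cz/5}$ for a small absolute $c$. Also $\E4^{\pi_0(4)+\dots+\pi_p(4)}\leq C^p$. Summing over the number $z\geq p$ of extra frogs and the positions of $p$ collisions, we bound the rest of \eqref{eq:collide} by
\[
C^pe^{c(n+k)}\sum_{z\geq p}e^{-cz/5}\Bigl(1+\frac{6p}d\Bigr)^z\binom dp\binom zp\Bigl(\frac{12z}d\Bigr)^p.
\]
The product of the last three factors is at most $(12z^2)^p/p!^2\leq C^pe^{cz/20}$, and $6p/d\leq c/20$ for small $c_1$. This proves \eqref{eq:collide}.
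\end{proof}

\begin{proof}[Proof of (b)]
\emph{The limit operator.} Let
\[\ell_u^\infty(\sigma)=\frac1{1-e^{-1}}\int\sum_k\frac{e^{-1}}{k!}N^u(k)\,d\sigma,\qquad L^\infty\sigma=\sum_u(\ell_u^\infty-\ell_{u-1}^\infty)(\sigma)r_u^\infty.\]
Since $\ell_u^\infty(r_s^\infty)=\1_{s\leq u}$, the operator $L^\infty$ is a projection. We claim that $\|L-L^\infty\|=o_d(1)$. Because \eqref{eq:master} improves all the weights, we may assume that $k,k_1,n_1$ are bounded.

The estimate above shows that $\P[V\geq2]=o_d(1)/d$. A single collision matters only if a frog of family $1$ takes direction $0$. In that case the special child gets $\pi_1(U)$ inputs, all in the round of the first input. The glued processor makes $\pi_0(U)$ outputs in that round, and one more when the ancestor of the colliding frog is released. Now $U\to1$, so $\pi_0(U)$ and $\pi_1(U)$ are asymptotically independent $\Poi(1)$ variables. An extra frog reaches an unvisited child with probability tending to $e^{-1}$, and it then releases $\Poi(1)$ frogs. So each special output starts a branching process of mean total size $1/(1-e^{-1})$, each member of which takes direction $0$ with probability $1/(d+1)$. The tail bound on the number of extra frogs gives uniform integrability, and the claim follows.

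Let $\Pi$ be the spectral projection of $L$ for the spectrum near $1$. Then $\|\Pi-L^\infty\|=o_d(1)$ and $\|L(1-\Pi)\|\leq\rho=o_d(1)$. Since $\|\sum c_ur_u^\infty\|$ is comparable to $\sum|c_u|$, the vectors $r_u=\Pi r_u^\infty$ form a basis of the range of $\Pi$ with the same property. This defines the $\ell_u$. It remains to show that $Lr_u=r_u$.

\emph{No delay.} At horizon $0$ the range is a line, so $Lr_0=\Lambda r_0$ with $\Lambda$ near $1$. Suppose $\Lambda<1$. Then $\Psi$ contracts a small ball around $\nu_*$, in an equivalent norm. By Lemma~\ref{lem:multi}, the ball is still mapped into itself at a slightly larger density. The iterates of $\nu_*$, and hence those of $\delta_0$, then have means below $A$. This contradicts Proposition~\ref{prop:crit}.

Suppose $\Lambda>1$, and write $\Psi^j\delta_0-\nu_*=x_jr_0+y_j$ with $\Pi y_j=0$. This tends to $0$ by dominated convergence. If $|x_j|>\|y_j\|$ for one large $j$, then by (a) this persists and $|x_j|$ increases, which is impossible. So eventually $|x_j|\leq\|y_j\|$ and $\|y_{j+1}\|\leq2\rho\|y_j\|$. On the other hand, a vertex at depth $j$ is reached by first steps alone with probability at least $(1-e^{-\mu/(d+1)})^j\geq4^{-j}$. The frogs at depth $j$ thus contribute at least $c4^{-j}$ to the mean of $\nu_*$, and nothing to that of $\Psi^j\delta_0$. This is a contradiction, so $\Lambda=1$.

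\emph{Positive delay.} Take static processors $N\leq N'$ that agree below $k_*$. The associated \emph{switch of lag $u$} acts as $N$ until $u$ rounds after its $k_*$th input, and as $N'$ from then on. Gluing a switch with static processors gives a switch of the same lag, by a rule for $(N,N',k_*)$ that does not involve $u$. Hence
\begin{equation}\label{eq:switch}
L^jr_u^\infty=d^j\bigl(\text{law of the switch of lag $u$}-\text{law of }N\bigr)
\end{equation}
for a random triple whose law depends only on $j$. In particular, the norm of a linear combination of the $L^jr_u^\infty$ is the same for all $1\leq u\leq t$ and all horizons.

At horizon $1$, restriction to horizon $0$ commutes with $L$, and its kernel meets the range of $\Pi$ in the line through $r_1$. So $r_1$ is an eigenvector. By \eqref{eq:switch}, $\int N^1(1)\,d(L^jr_1^\infty)=\int N(1)\,d(L^jr_0^\infty)$, which has a nonzero limit. So the eigenvalue is $1$. It follows that $\|L^j(L-1)r_u^\infty\|\leq C\rho^j$ for every $u$. The inverse of $L$ on the range of $\Pi$ has norm at most $2$, so $(L-1)r_u=0$. The last assertion of (b) follows from \eqref{eq:switch} as $j\to\infty$.
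\end{proof}

\begin{proof}[Proof of (c)]
By \eqref{eq:ell} and \eqref{eq:switch}, $\ell_u\Psi_2(r_x,r_y)$ is a limit of multiples of mixed differences of $N^u(1)$, in systems that are static except for two switches of lags $x$ and $y$. Each switch gets its triggering input in round $0$, or when the other one switches, or never. If $u<\max(x,y)$, one of them has had no effect and the difference is $0$. If $\max(x,y)\leq u<x+y$, exactly those triggered in round $0$ have switched. If $u\geq x+y$, the system has reached its final state. Therefore
\[\ell_u\Psi_2(r_x,r_y)=\1_{x,y\leq u}(B-S\1_{x+y>u}),\]
where $B=\ell_0\Psi_2(r_0,r_0)$ and $B-S=\ell_1\Psi_2(r_1,r_1)$. This gives \eqref{eq:Q}.

For the limits, let $\nu=\Po(1+x_0,1+x_1)$ with $0\leq x_0\leq x_1$ small. By what we have proved and Lemma~\ref{lem:lln}, $\ell_1(\Psi\nu-\nu)$ equals both $Bx_1^2-S(x_1-x_0)^2+O(x_1^3)$ and $m_1'-m_1$, up to $o_d(1)$. Expand \eqref{eq:limit} at $\bar\mu=1/e$. Up to $O(x_1^3)$, we find $m_1'-m_1=x_1^2/(2e-2)$ when $x_0=x_1$, and $m_1'-m_1=-x_1^2/(2e-2)$ when $x_0=0$.
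\end{proof}

\section{An equation for the late outputs}\label{sec:equation}

For a static law $\zeta$ and a general law $\nu$, define
\[
\dist(\zeta)=\inf_{\zeta_-\preceq\zeta\preceq\zeta_+}\bigl(\|\zeta_--\nu_*\|+\|\zeta_+-\nu_*\|\bigr),\qquad e_\nu(u)=\dist(\nu^u)+|\theta_\nu(u)|,
\]
where $\zeta_\pm$ are static. In a monotone coupling, the three processors differ somewhere on $[K]=\{1,\dots,K\}$ with probability at most $\sum_{k\leq K}\E[N_+(k)-N_-(k)]$. So on $[K]$, the laws $\zeta$ and $\nu_*$ differ by at most $C2^K\dist(\zeta)$, both in total variation and in the sum of their means. With H\"older's inequality, this also gives
\begin{equation}\label{eq:distnorm}
\|\zeta-\nu_*\|\leq C_d\dist(\zeta)^{0.98}\qquad\text{for tame }\zeta.
\end{equation}

Say that $\nu$ is \emph{$(t,\eps)$-regular} if it is tame at horizon $t$, if $\eps\geq t^{-0.6}$, and if
\[e_\nu(u)\leq\omega(u):=\eps(t/u)^{0.6}\qquad\text{for }1\leq u\leq t.\]
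Let $J=\lfloor\frac1{10}\log_d(1/\eps)\rfloor$ and $\kappa=C_0/\log d$, where the absolute constant $C_0$ is chosen below. In the next two propositions $\eps$ is sufficiently small, depending on $d$.

\begin{prop}\label{prop:apriori}
If $\nu$ is $(t,\eps)$-regular, then $\nu'=\Phi^J\nu$ is tame, and $(\nu')^t$ lies stochastically between two laws that are within $\eps^{1+\kappa}$ of $\nu_*+\theta_\nu(t/2)r_0$ and $\nu_*+\theta_\nu(t)r_0$. Moreover,
\[e_{\nu'}(t)\leq C\bigl(|\theta_\nu(t/2)|+|\theta_\nu(t)|+\eps^{1+\kappa}\bigr).\]
\end{prop}

A \emph{barrier} is a function $f(u)=\sum_{i=1}^3c_iu^{p_i}$ with $-0.42\leq p_i\leq p_0$ and $c_ip_i\geq0$, where $p_0$ is fixed. Its size at $t$ is $|f|=\sum|c_i|t^{p_i}$. Define $Q[f]$ by \eqref{eq:Q}, with the sum replaced by an integral against $df(x)\,df(y)$. That integral equals $f^2-(f*f)'$, so
\begin{equation}\label{eq:gamma}
Q[f](t)=S\sum_{i,j}c_ic_jt^{p_i+p_j}\Bigl(\frac{\Gamma(1+p_i)\Gamma(1+p_j)}{\Gamma(1+p_i+p_j)}-\lambda_d\Bigr).
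\end{equation}
By log-convexity of $\Gamma$, the ratio exceeds $1$ when $p_i,p_j$ have opposite signs, and it decreases in $|p_i|$ and $|p_j|$ when they have the same sign. This gives two inequalities, for $c_i\geq0$ and some $q>0$ depending on the exponents:
\begin{align}
Q[f]&\leq-q|f|^2&&\text{if }f=c_1u^\beta+c_2u^{\beta'}-c_3u^{-\alpha},\ \alpha>a,\ \beta,\beta'>b;\label{eq:super}\\
Q[f]&\geq q|f|^2-Cc_1c_3t^{\beta-\alpha}&&\text{if }f=c_1u^\beta-c_3u^{-\alpha},\ 0<\alpha<a,\ 0<\beta<b.\label{eq:sub}
\end{align}
Given a \emph{width} $w$, let $\bar\theta(t)$ be the average of $\theta(u)$ over the integers in the window $(1-w)t<u\leq t$.

\begin{prop}\label{prop:compare}
Fix $\varrho\in(0,1/4)$. Let $\nu$ and $\nu'=\Phi^J\nu$ be $(t,\eps)$-regular, let $\eps^{\kappa/10}\leq w\leq1/10$, and let $f$ be a barrier with $|f|\leq\eps$.
\begin{enumerate}[(a)]
\item If $\theta_\nu\geq f-\eps w$ on $[1,t]$ and $\bar\theta_{\nu'}(t)\geq f(t)$, then
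\[\bar\theta_{\Phi\nu'}(t)\geq f(t)+Q[f](t)-C'\eps^2w^{1/10}.\]
\item If $\theta_\nu\leq f+\eps w^{1/2}$ on $[\varrho t,t]$ and $\bar\theta_{\nu'}(t)\leq f(t)$, then
\[\bar\theta_{\Phi\nu'}(t)\leq f(t)+Q[f](t)+C'\varrho^{1/2}|f|^2+C''\eps^2w^{1/10}.\]
\end{enumerate}
Here $C'$ depends only on $p_0$, and $C''$ only on $p_0$ and $\varrho$.
\end{prop}

\subsection{Removing short delays}
For $K\geq1$, let $[P]=\min(P^{(K)},K)$. Consider processors that satisfy the tame moment bounds, up to a factor of $2$. Except with probability $C_dd^{-K/8}$, each has $H\leq K/2$, and their glued envelopes send at most $K$ frogs in each direction when given $\sqrt dK$ inputs. This follows from Lemma~\ref{lem:lln}(a). Say that a glued system is \emph{$K$-bounded} if these bounds hold throughout it. We also have
\begin{equation}\label{eq:clip}
\E\bigl|\ell_u(\delta_P-\delta_{[P]})\bigr|\leq C_dd^{-K/20}.
\end{equation}
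Indeed, capping the outputs of $P^{(K)}$ costs at most $C\E[2^H;H>K/2]$. For the inputs, use $\ell_u=\ell_uL$: after gluing, $P$ and $P^{(K)}$ act alike unless they get more than $K$ inputs. Cauchy--Schwarz and Lemma~\ref{lem:lln}(a) then give the bound.

\begin{lemma}\label{lem:crude}
Let $\zeta$ be static, with $\Psi^i\zeta$ tame for $i\leq j$. If $d^j\leq\sqrt u$, then $\nu=\Phi^jD\zeta$ satisfies
$\|\nu^u-\Psi^j\zeta\|+|\theta_\nu(u)-\theta_{\Psi^j\zeta}|\leq C_du^{-10}$.
\end{lemma}
\begin{proof}
Take $K=u^{1/5}$. If the system is $K$-bounded, Lemma~\ref{lem:blur} shows that the response to at most $K$ inputs is delayed by at most $3Kd^j$. This is at most $u/K$ for large $u$. Now use \eqref{eq:lip} and \eqref{eq:clip}. All the errors are at most $C_due^{-cK}$.
\end{proof}

For the rest of this section, $K=\lceil100\log_d(1/\eps)\rceil$. All the systems we consider are then $K$-bounded except with probability $\eps^5$, and we drop errors of size $\eps^4$ without comment. We write $\lesssim$ for an inequality up to a factor $C_d2^{CK}$. Choose $C_0$ so that the finitely many such factors below are at most $\eps^{-\kappa/10}$. Then take $d$ so large that $\kappa<1/100$ and $\rho^J\leq\eps^{2\kappa}$ for small $\eps$. This is possible because $\rho=o_d(1)$. Put $s=t\eps^\kappa$.

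\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
The \emph{lag} of $P\sim\nu$ is the least $u$ with $N^u=N^t$ on $[K]$. By regularity, it exceeds $u$ with probability $\lesssim\omega(u)$. Couple $P$ with $P_*\sim\nu_*$ so that $N^t=P_*$ on $[K]$ except with probability $\lesssim\eps$. Let $\hat P=P_*$ if this equality holds and the lag is at most $s$. Otherwise let $\hat P=[P]$. Write $\hat\nu$ for the law of $\hat P$, and put $\hat\sigma=\hat\nu-\nu_*$ and $\hat\theta=\theta_{\hat\nu}$. Then $\|\hat\sigma\|\lesssim\omega(s)$, so $\|\hat\sigma\|\leq\eps^{1-0.7\kappa}$. By \eqref{eq:lip} and \eqref{eq:clip},
\begin{equation}\label{eq:hat}
\hat\theta\geq\theta_\nu\text{ on }[0,t],\qquad\hat\theta=\theta_\nu\text{ on }[Ks,t].
\end{equation}
Let $\nu''=\Psi^J\hat\nu$. Proposition~\ref{prop:expand} gives
\begin{equation}\label{eq:rankone}
\Bigl\|\nu''-\nu_*-\sum_u\Delta\hat\theta(u)r_u\Bigr\|\leq\rho^J\|\hat\sigma\|+CJ\|\hat\sigma\|^2\leq2\eps^{1+1.3\kappa}.
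\end{equation}
Lemma~\ref{lem:slow} and monotonicity give $\dist(\Psi^j\nu^t)\leq C\eps$ for $j\leq J+1$. By (T), all the iterates of $\nu$, $\nu^t$, and $\hat\nu$ that we use are tame.

Build $P'\sim\nu'$, $P''\sim\nu''$, and $\bar P\sim\Psi^J\nu^t$ from the same $d^J$ bottom processors and the same directions. Call the system \emph{bad} if two of the bottom lags exceed $t\eps^{0.2}$. This has probability $\lesssim d^{2J}\eps^{1.76}$, hence at most $\eps^{1.5}$. For schedules with at most $\sqrt dK$ inputs, we have $P'\leq P''\leq\bar P$. If the system is not bad, the delays that we removed add up to at most $s+d^Jt\eps^{0.2}+2d^J\leq2s$. So Lemma~\ref{lem:blur} gives
\begin{equation}\label{eq:couple}
D^{2Ks}P''\leq P'\leq P''.
\end{equation}
Bad systems, and larger numbers of inputs, contribute at most $\eps^{1.4}$ to the norms. Since $2K^2s\leq t/2$, the proposition follows from \eqref{eq:hat}--\eqref{eq:couple}, \eqref{eq:lip}, and the last assertion of Proposition~\ref{prop:expand}(b).
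\end{proof}

\subsection{Establishing Proposition~\ref{prop:compare}}
Keep this notation, and let $h=wt$.

\begin{lemma}\label{lem:step}
Under the hypotheses of Proposition~\ref{prop:compare}, $|\bar\theta_{\nu'}(t)-\bar\theta_\nu(t)|\leq\eps w$, and $\bar\theta_{\Phi\nu'}(t)-\bar\theta_{\nu'}(t)$ is within $\eps^2w$ of the window average of $Q[\hat\theta]$.
\end{lemma}
\begin{proof}
For a law $\zeta$, put $\mathcal D(\zeta)=\bar\theta_{\Psi\zeta}(t)-\bar\theta_\zeta(t)$. By \eqref{eq:rankone} and Proposition~\ref{prop:expand}, $\mathcal D(\nu'')$ is within $C\eps^{2+0.6\kappa}$ of the window average of $Q[\hat\theta]$. We compare $\mathcal D(\nu')$ with $\mathcal D(\nu'')$.

Let $y\in[0,\infty]$ be the first round $u$ at which $N^u$ for $P'$ equals $\bar P$ on $[K]$. By regularity of $\nu'$, we have $\P[y>u]\lesssim\omega(u)$ for $u\leq t$. Hence $\E\min(y,u)\lesssim u\omega(u)$. Couple $\bar P$ with $P_*\sim\nu_*$ so that they agree on $[K]$ except with probability $\lesssim\eps$, and reset $y=\infty$ if they disagree. Call the sample \emph{slow} if $y>t/(4dK^2)$. This has probability $\lesssim\eps$.

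Let $\varphi(P)=\bar\theta_{\delta_{[P]}}(t)$. By \eqref{eq:lip}, delaying $P$ by at most $x$ changes $\varphi(P)$ by $\lesssim\min(1,x/h)$. It does not change $\varphi(P)$ at all if $P$ is static and $x\leq t/2K$. Take $d$ independent copies of the whole coupling. Since $\ell_uL=\ell_u$,
\[
\mathcal D(\nu')=\E\Bigl[\varphi\bigl(G(P_1',\dots,P_d')\bigr)-\sum_i\varphi\bigl(G(P_{*1},\dots,P_i',\dots,P_{*d})\bigr)\Bigr],
\]
and likewise for $\nu''$. Replace the $P_i'$ by the $P_i''$ one at a time. The $i$th replacement changes the bracket by a mixed difference of $\varphi\circ G$. One difference replaces $P_i'$ by $P_i''$, and the other replaces all the remaining arguments by the $P_{*j}$. This mixed difference vanishes if no copy is slow. By Lemma~\ref{lem:blur} and \eqref{eq:couple}, it is always
\[
\lesssim\min\Bigl(\frac{\min(y_i,s)}h+\1\{i\text{ is bad}\},\ \sum_{j\neq i}\frac{\min(y_j,h)}h\Bigr).
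\]
If some $j\neq i$ is slow, use the first bound. If $i$ is slow but not bad, the minimum is at most $\sum_{j\neq i}\min(y_j,s)/h$. If $i$ is bad, use the second bound. By independence,
\[
|\mathcal D(\nu')-\mathcal D(\nu'')|\lesssim\eps\,\frac{s\omega(s)}h+\eps^{1.5}\omega(h)\lesssim\frac{\eps^{2+0.4\kappa}}w.
\]
So this difference is at most $\eps^{2+0.2\kappa}$. The extra delay in $\Phi=D\Psi$ matters only if some copy is slow, and it costs $\lesssim\eps/h\leq\eps^{2.5}$. This proves the second claim. In the same way, $|\bar\theta_{\nu'}(t)-\bar\theta_{\nu''}(t)|\lesssim\eps s/h+\eps^{1.5}$. With \eqref{eq:hat} and \eqref{eq:rankone}, this proves the first.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
Write $\theta=\theta_\nu$, regarded as a step function. By \eqref{eq:hat}, $\hat\theta=\theta$ on $[\min(w,\varrho)t,t]$. Let $I(u)$ be the double sum in $Q[\hat\theta](u)$. Constants here may depend on $p_0$. Note that $0\leq uf'(u)\leq C|f|(t/u)^{0.42}$ for $u\leq t$.

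We use one comparison in both parts. Suppose that $m_1,m_2$ are measures on $(x_0,u]$ with $m_1(x,u]\leq m_2(x,u]+z$ for all $x$. Then
\begin{equation}\label{eq:tails}
m_1^{\otimes2}\{x+y>u\}\leq m_2^{\otimes2}\{x+y>u\}+2z\,m_2(x_0,u]+z^2,
\end{equation}
because the set is increasing and $m_2+z\delta_u$ has larger tails than $m_1$.

(a) We have $|Q[\hat\theta]|\leq\eps^{1.5}$. So by Lemma~\ref{lem:step} there is nothing to prove if $\bar\theta_{\nu'}(t)\geq f(t)+\eps w$. Otherwise $\bar\theta(t)\leq f(t)+2\eps w$. Combined with the pointwise lower bound, this shows that the window average of $|\theta(u)-f(t)|$ is at most $C\eps w$. So the term $B\theta(u)^2$ averages to $Bf(t)^2+O(\eps^2w)$.

We bound $I(u)$ from above. For pairs with $x,y>h$, apply \eqref{eq:tails} with $m_1=d\theta$, $m_2=df$, and $z=|\theta(u)-f(u)|+2\eps w$. The average error is at most $C\eps^2w^{0.58}$. For $x\leq h$, the window average of $\theta(u)-\theta(u-x)$ is at most $C\eps x/h$ by telescoping. It is also at most $C\eps w$, by the previous paragraph. So the remaining pairs contribute on average at most
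\[
C\eps\sum_{1\leq x\leq h}\Delta\hat\theta(x)\min(x/h,w)\leq\frac{C\eps}h\sum_{0\leq x<wh}\bigl(\theta(t)-\hat\theta(x)\bigr)\leq C\eps^2w^{0.16},
\]
where we used $\hat\theta(x)\geq-C\eps(t/x)^{0.42}$ for $x\geq1$. Finally, $Q[f]$ varies by $O(\eps^2w)$ over the window.

(b) As before, we may assume that $\bar\theta(t)\geq f(t)-2\eps w$. Then the window average of $|\theta(u)-f(t)|$ is at most $C\eps w^{1/2}$. We bound $I(u)$ from below by keeping only $x,y>\varrho t$. Apply \eqref{eq:tails} with $m_1=df$, $m_2=d\theta$, and $z=|\theta(u)-f(u)|+2\eps w^{1/2}$. The average error is at most $C\eps w^{1/2}\omega(\varrho t)$. The pairs with $\min(x,y)\leq\varrho t$ contribute at most $C\varrho^{0.58}|f|^2$ to the integral in $Q[f]$.
\end{proof}

\section{Relaxation at the critical density}\label{sec:relax}

Write $\theta_k$ and $e_k$ for $\theta_{\nu_k}$ and $e_{\nu_k}$, allowing $k=\infty$. We take $d$ so large that $a\in(0.39,0.4)$ and $b\in(0.99,1.01)$. In this section constants may depend on $d$ and on the exponents chosen, unless we call them absolute. The cover time will be deduced from the next two propositions.

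\begin{prop}\label{prop:quiet}
Fix $\delta\in(0,1/100)$, and take $\alpha_-<a<\alpha$ and $\beta>b$ sufficiently close to $a$ and $b$. There is $k_0$ such that, with
\[T_k=\frac{k_0}{10}\Bigl(\frac k{k_0}\Bigr)^{1/\alpha+(1-\delta)/\beta},\]
the law $\nu_k$ is tame at horizon $4T_k$, and $e_k(u)\leq C(u^{-\alpha_-}+k^{-\delta}(u/T_k)^\beta)$ for $1\leq u\leq4T_k$.
\end{prop}

\begin{prop}\label{prop:ignite}
For every $\delta>0$ and all large $n$, a branch of height $n$ with one input makes at least $A/4$ outputs within $n^{1/a+1/b+\delta}$ rounds with probability at least $1/2$.
\end{prop}

We often rescale time as follows. If $\nu_h^\tau\succeq\zeta$ for a static law $\zeta$, then $\nu_h\succeq D^\tau\zeta$. Lengthening every later delay to $\tau$ gives
\begin{equation}\label{eq:rescale}
\nu_{h+j}^{\tau u}\succeq(\Phi^jD\zeta)^u\qquad\text{and}\qquad\theta_{h+j}(\tau u)\geq\theta_{\Phi^jD\zeta}(u).
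\end{equation}

\subsection{Starting just above the fixed point}

\begin{lemma}\label{lem:escape}
Fix $\alpha\in(0.3,a)$, $0<\xi\leq\kappa/2000$, and $M$. There is $t_1$ such that the following holds for all small $x>0$. Let $\zeta$ be tame and static, with $\|\zeta-\nu_*\|\leq Mx$ and $|\theta_\zeta-x|\leq x^{1.2}$. Put
\[\zeta_j=\Phi^jD\zeta,\qquad x_j=(1/x-Bj)^{-1},\qquad z_j(u)=(x_j/x)^4(u/t_1)^{-\alpha}.\]
As long as $0<x_j\leq x^{1-\xi}$, the law $\zeta_j$ is tame at every horizon, and for all $u\geq1$,
\[\theta_{\zeta_j}(u)\geq x_j/2-z_j(u),\qquad e_{\zeta_j}(u)\leq C\bigl(x_j+z_j(u)\bigr).\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:slow} and take reciprocals. This shows that $\Psi^j\zeta$ is within $Cx_j$ of $\nu_*$, and that $\theta_{\Psi^j\zeta}=x_j+O(x_j^2x^{-0.8})$. Since $\zeta_j\preceq\Psi^j\zeta$, we get tameness from (T), and $\theta_{\zeta_j}\leq2x_j$. Let
\[E_j=x_j+z_j,\qquad f_j=x_j-(x_j/x)^4x^{1+5\xi}-z_j.\]
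At time $u$, use a small constant width $w_0$ if $z_0(u)\geq x$, and the width $x^{\kappa/20}$ otherwise. We prove by induction on $j$ that $\bar\theta_{\zeta_j}\geq f_j$ and $e_{\zeta_j}\leq C_1E_j$. We choose $C_1$, then $w_0$, then a small $\eps_1$, and then $t_1$.

\emph{Case $E_j(u)\geq\eps_1$.} There is $t_0$, independent of $t_1$, such that $e_{\zeta_j}(v)\leq\eps_1/4$ for all $v\geq t_0/2$, all $j$, and all small $x$. For $j$ up to a large constant $j_0$ this is Lemma~\ref{lem:crude}. For larger $j$ it follows from that lemma and $\Phi^{j_0}\delta_0\preceq\zeta_j\preceq\Psi^j\zeta$. Since $f_j(u)\leq-\eps_1/2$, both claims hold if $u\geq t_0$. They hold for $u<t_0$ when $t_1$ is large, because $e_{\zeta_j}$ is bounded.

\emph{Case $E_j(u)<\eps_1$ and $d^j\leq\sqrt{u/2}$.} Both claims follow from Lemma~\ref{lem:crude}.

\emph{The remaining case.} Let $\eps=2C_1E_j(u)$. Then $j>J$, and all the earlier laws are $(u,\eps)$-regular. They satisfy $|\theta_{\zeta_i}|\leq2E_j$, a bound not involving $C_1$. So Proposition~\ref{prop:apriori} gives the claim for $e_{\zeta_j}(u)$ if $C_1$ is large. Put $i=j-1$. By \eqref{eq:gamma} and the definition of $f_i$,
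\begin{align*}
Q[f_i]&\geq Bx_i^2-2Bx_i(x_i-f_i)+qz_i^2,\\
f_{j}-f_i&\leq Bx_i^2-4Bx_i(x_i-f_i)+Cx_i^3.
\end{align*}
So $Q[f_i]-(f_j-f_i)\geq Bx^{5\xi}x_i^2+qz_i^2$. If $z_0(u)\geq x$, then $z_i\geq x_i$, and this exceeds $C'\eps^2w_0^{1/10}$. Otherwise it exceeds $C'\eps^2x^{\kappa/200}$. Also $f_{i-J}\geq f_i-CJx_i^2$. Proposition~\ref{prop:compare}(a) completes the induction.
\end{proof}

\begin{cor}\label{cor:lower}
Let $\alpha<a$, let $\xi>0$ be small, and let $k$ be large.
\begin{enumerate}[(a)]
\item $e_\infty(u)\leq Cu^{-\alpha}$ for all $u\geq1$.
\item For all $u\geq1$, we have $\theta_k(u)\geq-Cu^{-\alpha}$, and $\nu_k^u$ dominates a static law within $C(u^{-\alpha}+1/k)$ of $\nu_*$.
\item $\theta_k(u)\geq k^{-1+\xi/2}$ for $u\geq k^{1/a+20\xi}$.
\end{enumerate}
\end{cor}
\begin{proof}
Obtain $\zeta$ from $\nu_*$ by adding one output at the first input, with the probability that makes $\theta_\zeta=x$. Taking $j>u$ and $x\to0$ in Lemma~\ref{lem:escape} gives (a).

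Now let $x$ be of order $1/k$, let $K=\lceil\log^2k\rceil$, and replace $N\sim\zeta$ by $[N]$. Then $Y=\max_{j\geq0}(N(j)-j)$ is at most $K$, and it is $0$ with probability at least $0.3$. Take a branch of height $h=\lceil\log_2K\rceil$. With probability at least $0.9$, one input wakes at least $K$ of its frogs, as we see by following first steps only. So the number woken dominates $Y$. All active frogs eventually leave the branch, so its total output dominates $[N]$.

With at most $K$ inputs, they have all left after $\tau=(\log k)^C$ rounds, except with probability $k^{-10}$. Indeed, the number of frogs and the exit time of each have exponential tails on a polylogarithmic scale. Replace $[N]$ by $0$ on the exceptional event. The resulting law is within $k^{-4}$ of $\zeta$ and is dominated by $\nu_h^\tau$.

Apply Lemma~\ref{lem:escape} to this law, with an exponent close to $a$ and with $x$ chosen so that $x_{k-h}=x^{1-\xi}$. Then \eqref{eq:rescale} gives (c). Choosing instead $x_{k-h}=2x$ gives (b) for $u\geq k$, the factor $\tau$ being absorbed by the choice of exponent. For $u<k$, (b) follows from (a).
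\end{proof}

\subsection{The infinite tree}

\begin{lemma}\label{lem:infinite}
For every $\alpha'>a$, we have $\theta_\infty(u)\leq-cu^{-\alpha'}$ for all $u\geq1$.
\end{lemma}
\begin{proof}
Write $\theta,e$ for $\theta_\infty,e_\infty$. Since $\nu_\infty\preceq\nu_*$, we have $\theta\leq0$, and $e$ is nonincreasing.

We first show that $e(u)u^{0.6}$ is unbounded. Delete each sleeping frog with probability $p$. Let $\nu_*+\sigma$ be the law of the total output, so that $\sigma\to0$ as $p\to0$. By Lemma~\ref{lem:multi},
\[\sigma=L\sigma+O(\|\sigma\|^2)-p\mu_cv+o(p),\]
where $v$ is the change in $\Psi\nu_*$ caused by increasing $\eta$ by one. That change is at least the effect of giving one child an additional output, so $\ell_0(v)\geq1/2d$. Applying $\ell_0$ gives $p\leq C\|\sigma\|^2$, and then $\sigma-\Pi\sigma=O(\|\sigma\|^2)$. So the mean drops by at least $c\sqrt p$. On the other hand, an output in round $u$ is produced by a chain of at most $2u$ frogs, so it is lost with probability at most $2up$. If $e(u)\leq Cu^{-0.6}$, the mean would drop by at most $Cp^{0.6}$, a contradiction.

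Call $t_1$ a \emph{record} if it maximizes $e(u)u^{0.6}$ on $[1,t_1]$. At a large record, $\nu_\infty$ is $(t_1,e(t_1))$-regular, so Proposition~\ref{prop:apriori} gives
\begin{equation}\label{eq:record}
\theta(t_1/2)\leq-ce(t_1).
\end{equation}
We may assume that $\alpha'<0.42$. Take $\alpha\in(a,\alpha')$, and consider the barriers
\[f_z(u)=c'e(t_1)\bigl(z(u/t_1)^2-(u/t_1)^{-\alpha}\bigr).\]
Fix $\varrho$ with $C'\varrho^{1/2}\leq q/2$, where $q$ is from \eqref{eq:super}. By \eqref{eq:record}, we can fix a small $c'$ so that $\theta<f_0$ on $[\varrho t_1/2,t_1/2]$. Take $M$ large, then a small constant width $w$, and then $t_1$ large.

Let $z$ be the least number at least $M^{-2-\alpha}/2$ for which $\bar\theta\leq f_z$ on $[\varrho t_1/2,\infty)$. Suppose that $z>M^{-2-\alpha}/2$. Then equality holds at some $t\in(t_1/2,2Mt_1)$. Since $\theta(u)\leq\bar\theta((1+2w)u)$, Proposition~\ref{prop:compare}(b) applies at $t$, with $\eps=2e(t_1)$ and $\nu=\nu'=\Phi\nu'=\nu_\infty$. It gives $0\leq-q|f_z|^2/2+C''\eps^2w^{1/10}$, which is false for small $w$. Hence $z=M^{-2-\alpha}/2$, and
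\[e(Mt_1/2)\geq|\bar\theta(Mt_1)|\geq c'e(t_1)M^{-\alpha}/2>e(t_1)(M/2)^{-\alpha'}.\]
Let $t_2$ maximize $e(u)u^{0.6}$ on $[1,Mt_1/2]$. Then $t_2>t_1$ is a record, and $e(t_2)t_2^{\alpha'}\geq e(t_1)t_1^{\alpha'}$. Repeating this gives a sequence of records with bounded ratios along which $e(t)\geq ct^{-\alpha'}$. Now use \eqref{eq:record} and the monotonicity of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
We have $\P[2t<R<\infty]=(\nu_*-\nu_\infty^t)\{N(1)\geq1\}$. By Corollary~\ref{cor:lower}(a), this is at most $Ct^{-\alpha}$ for every $\alpha<a$. By Proposition~\ref{prop:apriori}, it is at least
\[|\theta_\infty(t)|\,r_0\{N(1)\geq1\}-Ct^{-\alpha(1+\kappa)}.\]
Here $r_0\{N(1)\geq1\}=e^{-1}+o_d(1)$. Choose $\alpha(1+\kappa)>a$ and apply Lemma~\ref{lem:infinite}.
\end{proof}

\subsection{Establishing Proposition~\ref{prop:quiet}}
A finite branch eventually releases all its frogs, so the expansion around $\nu_*$ fails at late times. The next lemma lets us extend the horizon as the height grows.

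\begin{lemma}\label{lem:double}
There are absolute constants $c,C$ with the following property. Let $t$ be large, $h\geq\log^2t$, and $\eps\leq\log^{-2}t$. If $\nu_h^t$ is tame and $\dist(\nu_h^t)\leq\eps$, then for $j=\lceil c/\eps\rceil$ the law $\nu_{h+j}^{2t}$ is tame and is dominated by a static law within $C\eps$ of $\nu_*$.
\end{lemma}
\begin{proof}
All constants in this proof are absolute. At horizon $1$, write $N^1(k_0,k)$ for the total output when there are $k$ inputs, of which $k_0$ arrive in round $0$. From $P\sim\nu_h$, define a processor of horizon $1$ whose round $0$ response is $N^t$ and which has $N^1(k_0,k)=N^{2t}(k)$ for $k_0\geq1$. Let $\zeta$ be its law. Identifying rounds $[0,t]$ with round $0$ and rounds $(t,2t]$ with round $1$ gives $\nu_{h+j}^{2t}\preceq(\Psi^j\zeta)^1$. By \eqref{eq:distnorm}, Lemma~\ref{lem:slow}, and (T), the round $0$ laws $\Psi^j\nu_h^t$ are tame, are close to $\nu_*$, and have $|\theta|\leq C\eps$, for $j\leq\lceil c/\eps\rceil$.

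Let $\|Y\|_\psi=\sup_{p\geq1}\|Y\|_p/p$. By Bernstein's inequality, an average of $d$ centered i.i.d.\ variables has norm at most $Cd^{-1/2}$ times that of one of them. Say that a law has \emph{size $M$} if
\[N^1(k_0,k)\leq M(\1_{k_0>0}+k_0/100)+k/100+Y\quad\text{for all }k_0\leq k,\qquad\|Y\|_\psi\leq M/100.\]
Wake all the frogs of the branch at once. Each makes at most $2t$ excursions from the leaves, so (W1) gives $N^{2t}(k)\preceq\Poi(Cdt)+\Bin(k,2/d)$. Thus $\zeta$ has size $Cdt$.

Glue processors of size $M$. Let $I$ be the number of children reached in round $0$, and let $K^0$ and $K^1$ count the departures up to rounds $0$ and $1$. Then
\[0.99K^1\leq k+\eta+M(I+K^0/100)+\textstyle\sum_iY_i.\]
We have $K^0\leq1.5d+2k_0+dY'$ with $\|Y'\|_\psi=o_d(1)$. For $k_0\leq400$, the proof of Lemma~\ref{lem:lln}(c) shows that $I\leq0.64d$ with probability $1-o_d(1)$, since $g(1)<0.64$. For larger $k_0$ we use $I\leq d$. So $(I+K^0/100)/d\leq0.66+k_0/200+Y''$ with $\|Y''\|_\psi=o_d(1)$.

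For fixed $k_0$, add the late inputs one at a time. An exponential martingale shows that $\sup_k(N^1-1.01K^1/d)$ has an exponential tail. A union bound over $k_0$ gives
\[N^1(k_0,k)\leq1.01K^1/d+k/400+W,\qquad\|W\|_\psi\leq C.\]
For $k_0=0$ we use the tameness of the round $0$ law instead. These bounds show that the glued law has size $\max(0.8M,C)$. So after $C\log(dt)$ steps the size is bounded. One more step, using $I\leq d$, gives $\|H\|_\psi\leq C$.

Now Lemma~\ref{lem:lln} applies. With $m_0=1$ and $m_1=1+y$, the map \eqref{eq:limit} reads $y'=e^{-1}g(y')+g(1)y$, and its iterates tend to $0$. So a bounded number of steps brings the law within any given absolute distance of $\nu_*$. From there we use Lemma~\ref{lem:slow}. The quadratic term for $\theta(1)$ is $B\theta(1)^2-S(\theta(1)-\theta(0))^2$. Since $B<S$, this is at most $-c\theta(1)^2$ whenever $\theta(1)\geq C\eps$. So after $i$ further steps $\theta(1)\leq C(\eps+1/i)$. The lemma follows from the norm bound of Lemma~\ref{lem:slow} and (T).
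\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quiet}]
Let $p_0$ be a large absolute constant, chosen at the end. Put
\[p_k(u)=k^{-\delta}\bigl((u/T_k)^\beta+(u/T_k)^{p_0}\bigr),\qquad f_k=p_k-cu^{-\alpha},\qquad E_k=p_k+Mu^{-\alpha_-}.\]
Here $c$ is from Lemma~\ref{lem:infinite}, and $M$ exceeds the constants of Corollary~\ref{cor:lower} for $\alpha_-$. For any given $M'$, we can take $k_0$ so large that
\begin{equation}\label{eq:floor}
p_k(u)+cu^{-\alpha}\geq M'/k\qquad\text{for all }k,u.
\end{equation}
Indeed, if $cu^{-\alpha}<M'/k$, then $kp_k(u)$ is at least a constant times a positive power of $k_0$.

Use the width $w(u)=u^{-\delta\kappa/50}$. We prove by induction on $k$ that for $u\leq4T_k$ the law $\nu_k^u$ is tame, $\bar\theta_k(u)\leq f_k(u)$, and $e_k(u)\leq C_2E_k(u)$, where $C_2$ is absolute and does not depend on $p_0$. For $u<k$ this follows from our results on $\nu_\infty$. So let $u\geq k$, which forces $k>k_0$.

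\emph{Case $u\leq2T_k$.} Let $\eps=2C_2E_k(u)$. Then $\eps\leq Ck^{-\delta}$ and $u\leq k^4$, so $w(u)\geq\eps^{\kappa/10}$ and $J\leq\log k$. The laws at heights $k-J-1,\dots,k-1$ are $(u,\eps)$-regular. Fix $\varrho$ with $C'\varrho^{1/2}\leq q/4$. At these heights and for $v\in[\varrho u,u]$,
\[-Mv^{-\alpha_-}\leq\theta(v)\leq\bar\theta\bigl(v+2w(v)v\bigr)\leq f_{k-1}(v)+\eps w(u)^{1/2}.\]
Proposition~\ref{prop:apriori} now gives tameness and the bound on $e_k(u)$, with an absolute $C_2$. Next, $|f_{k-1}|\geq c\eps u^{\alpha_--\alpha}$. If $2(\alpha-\alpha_-)<\delta\kappa/500$, Proposition~\ref{prop:compare}(b) and \eqref{eq:super} therefore give $\bar\theta_k(u)\leq f_{k-1}(u)-q|f_{k-1}|^2/2$. This is at most $f_k(u)$, by \eqref{eq:floor} and $f_{k-1}-f_k\leq Cp_k/k$.

\emph{Case $2T_k<u\leq4T_k$.} At heights in $[k-k^{2\delta},k)$ we know that $e(T_k)\leq3C_2k^{-\delta}$. Apply Lemma~\ref{lem:double} twice, ending at height $k$. Corollary~\ref{cor:lower}(b) supplies the lower bounds. This gives tameness and $e_k(u)\leq C_3k^{-\delta}$, where $C_3$ is absolute and does not depend on $p_0$. Choose $2^{p_0}\geq2C_3$. Then $C_3k^{-\delta}\leq f_k(u)\leq E_k(u)$, as needed.
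\end{proof}

\subsection{Establishing Proposition~\ref{prop:ignite}}

\begin{proof}
It suffices to prove the statement with $C_d\delta$ in place of $\delta$, for small $\delta$.

\emph{Step 1: reaching $n^{-2\delta}$.} Take $\alpha<a$ and $\beta<b$ close to $a$ and $b$, and take $\xi$ small. For $0.4n\leq k\leq n$, put
\[u_0=n^{1/\alpha+30\xi},\qquad p_k(u)=M\frac nk\,u_0^{-\alpha}(u/u_0)^\beta,\qquad f_k=p_k-Mu^{-\alpha}.\]
Let $y_k$ equal $n^{-1+\xi/2}$ for $k\leq n/2$ and $n^{-2\delta}$ for $k\geq3n/4$, and let it grow geometrically in between. Let $U_k$ be the largest integer with $p_k(U_k)\leq y_k$. We claim that $\bar\theta_k\geq f_k$ on $[1,U_k]$, with width $w=n^{-\delta\kappa/10}$.

For $u\leq u_0/4$ we have $f_k\leq-Mu^{-\alpha}/2$, so the claim follows from Corollary~\ref{cor:lower}(b) if $M$ is large. For larger $u$ and $k\leq n/2$ it follows from Corollary~\ref{cor:lower}(c). We continue by induction on $k$.

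Let $\iota=\delta\kappa/400$. We choose $\xi$ so small, and the exponents here and in Proposition~\ref{prop:quiet} so close to $a$ and $b$, that the bound in that proposition is at most $n^{\iota/2}(p_k(u)+Mu^{-\alpha})$ for $u\leq n^4$. This is possible because both are within a small power of $n$ of $u^{-a}+n^{-1}(u/n^{1/a})^b$. In particular $U_k\leq T_k$.

Let $U=U_{k-\lceil\log n\rceil}$ and $u_0/4<u\leq U$. Proposition~\ref{prop:compare}(a) applies with $\eps=n^\iota|f_k|\leq n^{-\delta}$, and its error is $o(|f_k|^2)$. The negative term in \eqref{eq:sub} is $O(u^{-\alpha}p_k)=o(p_k/n)$, while $f_k-f_{k+1}\geq p_k/2n$. Hence
\[\bar\theta_{k+1}(u)\geq f_{k+1}(u)+q|f_k|^2/2.\]
On $[U,U_{k+1}]$ the barrier increases by at most $Cy_k\log^2n/n=o(y_k^2)$. So the margin at $U$ and the monotonicity of $\bar\theta_{k+1}$ extend the claim to $U_{k+1}$.

\emph{Step 2: reaching a constant.} Let $\mathcal P(k,x,\tau)$ be the statement that $\nu_k^\tau$ dominates a tame static law $\zeta$ with $\theta_\zeta\geq x$ and $\dist(\zeta)\leq x^{0.9}$. Step~1, with $\zeta=\nu_k^{U_k}$, gives $\mathcal P(k,n^{-2\delta}/2,n^{1/a+1/b+\delta})$ for $3n/4\leq k\leq n$. Now take $\xi=\kappa/2000$. We claim that for $x\leq x_*$, where $x_*$ depends only on $d$,
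\begin{equation}\label{eq:boost}
\mathcal P(k,x,\tau)\quad\Longrightarrow\quad\mathcal P\bigl(k+j(x),\,x^{1-\xi/2},\,\tau x^{-C_d}\bigr),
\end{equation}
with $j(x)\leq C/x$ depending only on $x$.

Mix $\zeta$ with $\delta_0$ so that $\theta_\zeta=x$. By \eqref{eq:distnorm}, the result is within $C_dx^{0.88}$ of $\nu_*$. By Lemma~\ref{lem:slow}, applying $\Psi$ a total of $\lceil\log_2(1/x)\rceil$ times gives a law within $Cx$ of $\nu_*$ with $|\theta-x|\leq x^{1.3}$. By Lemma~\ref{lem:crude}, this is achieved up to an error $x^2$ at the cost of a factor $x^{-C_d}$ in time. Then apply Lemma~\ref{lem:escape} with $\alpha=1/3$, with $u=x^{-5}$, and with the last admissible $j$. Together with \eqref{eq:rescale}, this proves \eqref{eq:boost}.

Iterate \eqref{eq:boost} until $x>x_*$. The height increases by a deterministic $O(n^{2\delta})$. The values of $\log(1/x)$ decrease geometrically, so the time increases by a factor $n^{C_d\delta}$.

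\emph{Step 3: reaching $A$.} Let $\zeta^\circ$ be the static law with $N(k)=\min(\Poi(A),M)$ for all $k\geq1$. At $\bar\mu=1/e$, the map \eqref{eq:limit} has $m'>m$ for $m>1$. So Lemma~\ref{lem:lln} gives $\Psi\zeta^\circ\succeq\zeta^\circ$ for a large absolute $M$.

By Lemma~\ref{lem:slow}, the iterates under $\Psi$ of the law from Step~2 reach $\theta\geq c_0/2$ within $C/x_*$ steps, and they then have mean at least $1+c_0/4$. By Lemma~\ref{lem:lln}, they dominate $\zeta^\circ$ after a bounded number of further steps, and hence at all later steps. Fix a number of steps, depending only on $d$, that always suffices. The number of moves made in a system of this depth is tight, so by Lemma~\ref{lem:blur} it finishes within a bounded multiple of $\tau$ with probability $0.9$. Finally, choose the starting height in $[3n/4,n]$ so as to end at $n$.
\end{proof}

\section{The critical cover time}\label{sec:cover}

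\subsection{The lower bound}
Fix a small $\delta$, and let $\tau=n^{1/a+1/b-2\delta}$ and $r=\lceil n^\delta\rceil$. By Proposition~\ref{prop:quiet}, branches of height at least $n/3$ are tame at horizon $2\tau$. Let $\varnothing=v_0,v_1,\dots,v_n$ be a path to a leaf.

Give such a branch one input, and let $q_i$ be the probability that a given vertex at depth $i\leq r$ is visited by round $\tau$. The frogs at a vertex are independent of the time of its first visit. So by (W1),
\[A+2\geq\E N^{2\tau}(1)\geq\sum_{i\leq r/2}d^iq_i\,\mu d^{-i-1}/2\geq cr\,q_{r/2}.\]

Now let $1\leq i\leq n/2$, and give $\TT(v_i)$ a total of $n^9$ inputs in round $0$. By Lemma~\ref{lem:lln}(a), a vertex with $k$ inputs passes at most $k/2+\frac14\log^2n$ frogs to a given child by round $\tau$, except with probability $n^{-10}$. So with high probability $\TT(v_{i+2\log n})$ gets at most $\log^2n$ inputs. Any chain of frogs from there to $v_{i+r}$ starts with one of these inputs. Therefore $v_{i+r}$ is reached by round $\tau$ with probability at most $C\log^2n/r+o(1)=o(1)$.

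Take $i=r,2r,\dots$ up to $n/2$. By Markov's inequality, with high probability at least half of these blocks are not crossed in the experiment just described. In the frog model itself, with high probability no $v_i$ is visited $n^9$ times by time $n^7$. Indeed, even with all frogs awake, reversibility bounds the mean number at a vertex at a given time by $\mu(d+1)+1$. By monotonicity of processors, either $\Cc\geq n^6$ or each of those blocks takes more than $\tau$ rounds to cross. Hence $\Cc\geq cn\tau/r$ with high probability. This is the lower bound in Theorem~\ref{thm:main}(a).

\subsection{Producing many frogs}
From here on we count ordinary steps and give each frog its own path. We may ignore frogs or hold them up, since this can only delay visits. In this subsection $\mu$ is any number in $[d/10,d]$. A branch is \emph{$(M,t)$-productive} if, with probability at least $1/2$, one input yields $M$ outputs within $t$ steps.

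\begin{lemma}\label{lem:relay}
Let $v'$ be a child of $v$, and suppose that the branches $r$ levels below $v$ are $(M,t)$-productive. Suppose that either $d^r$ frogs are at $v$, or $r=1$ and $v$ has been visited. Then these frogs and those of $\TT(v)\setminus\TT(v')$ deliver at least $c_2M$ frogs to $v'$ within $t+9r$ steps, except with probability $e^{-c_2d^r}+e^{-c_2M}$. Here $c_2>0$ is absolute.
\end{lemma}
\begin{proof}
With probability at least $1/2$, a frog at $v$ descends $r$ levels within $2r$ steps without returning to $v$, and it then lands at a uniform vertex. When $r=1$ we use the frogs that slept at $v$. Except with probability $e^{-cd^r}$, at least $cd^r$ distinct branches outside $\TT(v')$ are entered and yield $M$ outputs each. By (W1), each output independently reaches $v'$ within $6r+1$ steps with probability at least $cd^{-r}$. Apply a Chernoff bound.
\end{proof}

\begin{lemma}\label{lem:grow}
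There is an absolute $A$ such that the following hold for $t\geq M\geq A/4$ and $M\leq x\leq e^{c\sqrt M}$, a range that includes $x=2M$.
\begin{enumerate}[(a)]
\item If the infinite branch is $(M,t)$-productive, then it is $(x,Cxt)$-productive.
\item Let $n$ be large, $h=\lceil3\log_dn\rceil$, $t\geq n$, $M\leq\log^3n$, and $x\leq n^{1.2}$. If all heights in $[h/2,n]$ are $(M,t)$-productive, then they are all $(x,Cxt)$-productive.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (b), and (a) is the case $k=\infty$ of the same argument. Let the branch have height $k$.

First let $k\leq3h$. Once the top vertex is visited, first steps alone reach $(d/20)^k$ leaves with probability at least $0.95$. For $y\leq n^{1.3}$, (W2) shows that the frogs there make a Poisson number of outputs within $yn^{0.1}$ steps, with mean at least $cyn^{0.1}20^{-k}\gg y$. So with probability $0.9$ the branch's own frogs make $y$ outputs within $yn$ steps.

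Now let $k>3h$, and let $m=Cx$ for a large $C$. Apply Lemma~\ref{lem:relay} repeatedly along a path. Use $r=1$ at the first vertex. After that use the largest $r$ with $d^r\leq c_2M$, or $r=1$ if $c_2M<d$, so that $d^r\geq\sqrt{c_2M}$. This shows that each vertex of depth at most $m$ and height at least $h$ is visited by time $10mt$, except with probability $e^{-c_2d}+3me^{-c'\sqrt M}\leq0.01$.

If $k-h\geq m$, then for each vertex $y$ of depth at most $m$, let $Z_y$ count the frogs at $y$ whose paths leave the branch within $6(m+1)$ steps. If $k-h<m$, consider instead the vertices $y$ of height $h$. If the frogs of $\TT(y)$ make $m$ outputs within $mn$ steps of its first visit, let $Z_y$ count those among the first $m$ that go on to leave the whole branch within $6m$ steps. Otherwise let $Z_y=0$.

In both cases the $Z_y$ are independent. By (W1), $Z=\sum Z_y$ has mean at least $cm$, and by Chebyshev's inequality it exceeds $\E Z/2$ with probability $0.9$. Also, $Z_y$ is independent of the time of the first visit to $y$. So the vertices not visited by time $10mt$ contribute more than $\E Z/10$ with probability at most $0.1$. The claim follows.
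\end{proof}

\subsection{The upper bound}
Fix a small $\delta$, and let $\tau=n^{1/a+1/b+2\delta}$, $X=n^{1+\delta}$, and $h=\lceil3\log_dn\rceil$. Start from Proposition~\ref{prop:ignite}, and use Lemma~\ref{lem:grow}(b) to double $M$ until it exceeds $\frac12\log^3n$. This costs a factor $n^{o(1)}$ in time. One more application shows that all heights in $[h/2,n]$ are $(x,x\tau)$-productive for $\log^3n\leq x\leq n^{1.2}$.

\emph{Starting the flow.} Let $r=\lceil\log\log n\rceil$. With high probability the initial frog reaches level $r$ within $n$ steps, and the frogs it wakes enter at least $r$ branches hanging off the geodesic to that point. With high probability one of these makes $n$ outputs within $n\tau$ steps. By (W1), at least $\sqrt n$ of them reach the root, and these visit every vertex down to level $r$.

Fix a child $v_1$ of the root. Once level $r$ has been visited, the proof of Lemma~\ref{lem:relay} shows that the frogs outside $\TT(v_1)$ deliver $X$ frogs to $v_1$ within $CX\tau$ steps, with high probability. It remains to show that $X$ frogs at $v_1$, with the help of the frogs in $\TT(v_1)$, visit a given leaf $v_n$ within $CX\tau$ steps, except with probability $o(d^{-n})$.

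\emph{The cascade.} Let $v_1,\dots,v_n$ be the path to the leaf. Give each $v_j$ its own independent supply of paths for the frogs delivered to it. For $1\leq j<n-h$, let $I_j$ be the least power of $d$ in $[\log^3n,X]$ with the following property. For every power of two $x\in[I_j,2X]$, a group of $I_j$ frogs at $v_j$ and the frogs of $\TT(v_j)\setminus\TT(v_{j+1})$ deliver $x$ frogs to $v_{j+1}$ within $Cx\tau$ steps. Put $I_j=\infty$ if there is no such power.

The $I_j$ are independent. By Lemma~\ref{lem:relay} and a union bound over $x$, we have $\P[I_j>y]\leq e^{-c_dy}$ for $d\log^3n\leq y\leq X$. A Chernoff bound then shows that $\sum_jI_j\leq X$ except with probability $e^{-c_dX}$. On this event, $I_j$ frogs at $v_j$ bring $I_{j+1}$ frogs to $v_{j+1}$ within $2C(I_j+I_{j+1})\tau$ steps, and the last stage brings $X$ frogs to $v_{n-h}$. The total time is at most $CX\tau$.

\emph{Reaching the leaf.} A walk from $v_{n-h}$ hits $v_n$ before $v_{n-h-1}$ with probability $1/(h+1)$. Its mean exit time from $\TT(v_{n-h})$ is at most $4d^h\leq4dn^3$. So it hits $v_n$ within $n^{3.1}\leq X\tau$ steps with probability at least $1/(2h+2)$. All $X$ walks miss with probability at most $e^{-X/(2h+2)}=o(d^{-n})$.

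A union bound over the leaves gives $\Cc\leq CX\tau=Cn^{\gamma+3\delta}$ with high probability. This completes the proof of Theorem~\ref{thm:main}.\qed

\begin{thebibliography}{ABBDS}
\bibitem[ABBDS]{ABBDS} A. Adhikari, J. Borga, T. Budzinski, W. Da Silva, and D. S\'enizergues, \emph{The longest increasing subsequence of Brownian separable permutons}, arXiv:2506.19123.
\bibitem[BL]{BL} B. Bond and L. Levine, \emph{Abelian networks I. Foundations and examples}, SIAM J. Discrete Math. \textbf{30} (2016).
\bibitem[CMRT]{CMRT} N. Cancrini, F. Martinelli, C. Roberto, and C. Toninelli, \emph{Mixing time of a kinetically constrained spin model on trees: power law scaling at criticality}, Probab. Theory Related Fields \textbf{161} (2015).
\bibitem[Dha]{Dha} D. Dhar, \emph{The abelian sandpile and related models}, Physica A \textbf{263} (1999).
\bibitem[DLP]{DLP} J. Ding, E. Lubetzky, and Y. Peres, \emph{Mixing time of critical Ising model on trees is polynomial in the height}, Comm. Math. Phys. \textbf{295} (2010).
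\bibitem[G\"ot]{Got} W. G\"otze, \emph{Complex dynamics of glass-forming liquids: a mode-coupling theory}, Oxford University Press, 2009.
\bibitem[Her]{Her} J. Hermon, \emph{Frogs on trees?}, Electron. J. Probab. \textbf{23} (2018), no.~17.
\bibitem[HJJ16]{HJJ2} C. Hoffman, T. Johnson, and M. Junge, \emph{From transience to recurrence with Poisson tree frogs}, Ann. Appl. Probab. \textbf{26} (2016).
\bibitem[HJJ19]{HJJ} C. Hoffman, T. Johnson, and M. Junge, \emph{Cover time for the frog model on trees}, Forum Math. Sigma \textbf{7} (2019).
\bibitem[JJ]{JJ} T. Johnson and M. Junge, \emph{The critical density for the frog model is the degree of the tree}, Electron. Commun. Probab. \textbf{21} (2016).
\bibitem[PR]{PR} G. Perrupato and T. Rizzo, \emph{Theory of kinetically-constrained-models dynamics}, arXiv:2212.05132.
\bibitem[SBT]{SBT} M. Sellitto, G. Biroli, and C. Toninelli, \emph{Facilitated spin models on Bethe lattice: bootstrap percolation, mode-coupling transition and glassy dynamics}, Europhys. Lett. \textbf{69} (2005).
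\end{thebibliography}

\end{document}
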